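# Polynomial-size linear relaxations of knapsack polytopes with gap 1 + o(1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every min-knapsack and every max-knapsack polytope on $n$ items has an explicit linear extended formulation of size $n^{O(1)}(1/\varepsilon)^{O(\log n/\log\log n)}$ whose integrality gap is at most $1+\varepsilon$ for all nonnegative objectives. Polynomial size therefore suffices for gap $1+1/\mathrm{polylog}\,n$. This settles two open problems: min-knapsack has a polynomial-size relaxation with bounded gap, and max-knapsack has $(1+\varepsilon)$-relaxations of size $f(\varepsilon)n^{O(1)}$. We also obtain semidefinite formulations of size $(n/\varepsilon)^{O(1)}$. The main tool is a family of approximate first-difference inequalities for lexicographic order, valid for exponentially many reference strings at once.

## 1. Introduction

For rational sizes $s_1,\dots,s_n>0$ and a rational $D$, let

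$$P^{\ge}=\operatorname{conv}\{x\in\{0,1\}^n: s\cdot x\ge D\},\qquad P^{\le}=\operatorname{conv}\{x\in\{0,1\}^n: s\cdot x\le D\}.$$

A *$(1+\varepsilon)$-relaxation* of either polytope $P$ is a convex set $Q$ with $P\subseteq Q\subseteq[0,1]^n$ such that, for **every** $c\ge0$,

$$\min_{P^\ge}c\cdot x\le(1+\varepsilon)\min_Q c\cdot x,\qquad\text{respectively}\qquad \max_Q c\cdot x\le(1+\varepsilon)\max_{P^\le}c\cdot x .$$

The set $Q$ may not depend on $c$. This is what allows it to replace a knapsack row inside a larger integer program. Objective-dependent formulations are treated in [4].

### Previous results

*Min-knapsack.* The exponentially many knapsack cover inequalities of Carr, Fleischer, Leung and Phillips [5] give gap 2. Bazzi, Fiorini, Huang and Svensson [2] obtained gap $2+\varepsilon$ with size $(1/\varepsilon)^{O(1)}n^{O(\log n)}$; see [11] for explicit constructions. Whether polynomial size allows any constant gap is stated as open in [2, 8]. To my knowledge, no subexponential-size relaxation with gap below 2 was known.

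*Max-knapsack.* Van Vyve and Wolsey [21] asked for $(1+\varepsilon)$-relaxations of size polynomial in $n$ and/or $1/\varepsilon$. Bienstock [3] achieved size $n^{O(1/\varepsilon)}$. Whether size $f(\varepsilon)n^{O(1)}$ is possible is called "a notorious open problem" in [2]. The Lasserre hierarchy gives semidefinite formulations of size $n^{O(1/\varepsilon)}$ [16]. The recent approximations of Gomory closures of packing problems [7] also have $1/\varepsilon$ in the exponent. For linear formulations of the matching polytope, such an exponent is necessary [20].

*Lower bounds.* Exact linear formulations can require size $2^{\Omega(\sqrt n)}$ [18]. For both problems, polynomial-size relaxation schemes require auxiliary variables [6, 9].

### New results

Let $n\ge16$ and $0<\varepsilon\le1/2$. Logarithms are binary.

**Theorem 1.** *Both $P^\ge$ and $P^\le$ have a $(1+\varepsilon)$-relaxation given by a linear extended formulation of size*
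$$n^{O(1)}\,(1/\varepsilon)^{O(\log n/\log\log n)} .$$

**Theorem 2.** *Both have a $(1+\varepsilon)$-relaxation given by a semidefinite extended formulation of size $(n/\varepsilon)^{O(1)}$.*

All implied constants are absolute. The formulations can be written down deterministically in time polynomial in their size and the input length.

Theorem 1 has the following consequences.

- For each fixed $k$, polynomial size suffices for gap $1+\log^{-k}n$.
- Size $f(\varepsilon)n^{O(1)}$ suffices for gap $1+\varepsilon$, because either $\varepsilon\ge1/\log n$ or $n<2^{1/\varepsilon}$.
- Size $n^{O(\log n/\log\log n)}$ suffices for gap $1+1/\mathrm{poly}(n)$.

Whether there is a *linear* formulation of size $(n/\varepsilon)^{O(1)}$ remains open.

### The idea

We express lexicographic order by first-difference inequalities. They resemble the *column inequalities* of Kaibel and Pfetsch [15], which say that an entry can be nonzero only if a suitable earlier entry is. Let $z\in\{0,1\}^N$, and let $\theta$ be the indicator vector of its first 1. Then $(\theta,z-\theta)$ is a vertex of their two-column packing orbitope, and the column inequalities read

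$$z_i\le\sum_{t\le i}\theta_t .$$

Together with $0\le\theta\le z$ and $\sum_t\theta_t\le1$, they determine $\theta$. If $z$ marks the positions where a binary number $y$ differs from a constant $a$, then $\theta$ decides whether $y>a$.

We construct one small linear program that implies these inequalities approximately for all $2^N$ constants $a$. The analysis can then compare partial knapsack sums with thresholds that depend on $c$, although the program does not. This lets us follow the dynamic program behind the classical approximation scheme [14].

Finding a first difference by fingerprinting is standard in communication complexity [17]. However, a feasible point of a relaxation need not be a distribution over integer points, so the error bound must itself follow from local constraints. A similar issue arises in LP decoding [10]. Section 3 resolves it with iterated polynomial fingerprints and a symmetry argument.

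## 2. Local relaxations

We use a sparse version of the Sherali–Adams construction [19].

A *system* has finitely many *registers*, each a variable with a finite range containing 0. Certain sets of registers are called *views*, and each register lies in some view. A *rule* is a condition on the registers of one view. Whenever we introduce a rule, the set of its registers is declared a view. An assignment to a set $U$ of registers is *legal* if it violates no rule whose view lies in $U$.

Consider real functions that depend only on a union $U$ of at most $d$ views. Let $V_d$ be their span. Let $\mathcal C_d$ be the cone generated by those that are nonnegative on the legal assignments to their set $U$. Restrictions of legal assignments are legal, so

$$\mathcal C_d\,\mathcal C_e\subseteq\mathcal C_{d+e}.$$

Write $f\preceq g$ if $g-f\in\mathcal C_d$ for an absolute constant $d$. Adding any number of inequalities of degree $d$ does not raise the degree.

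A *pseudo-expectation* of degree $d$ is a linear functional $\tilde{\mathbb E}$ on $V_d$ that is nonnegative on $\mathcal C_d$ and has $\tilde{\mathbb E}1=1$. Suppose there are $M$ views, each with at most $M'$ assignments. Then these functionals are the solutions of an explicit linear program of size $(MM')^{O(d)}$:

- The variables are the values of $\tilde{\mathbb E}$ on the basis functions $\prod_{\rho\in W}\mathbf 1[\rho=b_\rho]$, where $W$ lies in a union of $d$ views and all $b_\rho\ne0$.
- The constraints require $\tilde{\mathbb E}1=1$ and give the indicator of each assignment to such a union a nonnegative value, which is zero if the assignment is illegal.

Let $\tilde{\mathbb E}$ have degree $d+e$, and let $f\in\mathcal C_e$. If $\tilde{\mathbb E}f>0$, then $g\mapsto\tilde{\mathbb E}[fg]/\tilde{\mathbb E}f$ is a pseudo-expectation of degree $d$, the *conditional* one. If $\tilde{\mathbb E}f=0$, then $\tilde{\mathbb E}[fg]=0$ for all $g\in V_d$, since the indicators of the assignments to any $U$ sum to 1.

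### Experiments

A *measurement* is a finite family $(f_o)$ in some $\mathcal C_d$ with $\sum_of_o=1$. Its outcome $o$ has probability $\tilde{\mathbb E}f_o$. Examples are a random choice, where the $f_o$ are constants, and *reading* a register or a view, where they are the indicators of its assignments.

After outcome $o$ we may perform another measurement $(g^o_{o'})$, chosen depending on $o$. The combination is the measurement $(f_og^o_{o'})$. An *experiment* is such a sequence with a bounded number of steps, each of bounded degree. Its outcomes form an ordinary probability space. The definitions give three properties.

- **(P1)** Appending steps does not change the distribution of earlier outcomes. Steps that do not depend on each other's outcomes can be reordered. A step on which no other step depends can be omitted without changing the distribution of the rest.
- **(P2)** Given the outcomes of the initial steps, the remaining steps follow the conditional pseudo-expectation. Hence a bound proved for all pseudo-expectations also holds conditionally.
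- **(P3)** With probability 1, repeated readings of a register agree and the values read violate no rule.

Below, "pseudo-expectation" means one of sufficiently large absolute constant degree. Only boundedly many measurements are ever composed, so one absolute degree suffices for the whole paper.

## 3. Approximate first-difference inequalities

Let $\mathcal Y$ be a family of strings of binary registers, each of length at most $N$, and let $0<\eta\le1$. Let $r\ge2$ be least with $r^r\ge N$. Then $r^r=N^{O(1)}$ and $r=O(\log N/\log\log N)$. Choose a prime $q=O(r^3/\eta)$ with $q\ge2r^3/\eta$.

For each $y\in\mathcal Y$ we add *fingerprint registers* with range $\mathbb F_q$. Pad $y$ with constant zeros and place it on the leaves of the complete $r$-ary tree of height $r$. At leaf $t$ put $H(t)=y_t$. For a node $p$ of height $h\ge1$ with children $p_1,\dots,p_r$, add registers and defining rules

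$$G(p,u,\lambda,j)=\sum_{k=1}^{j}\lambda^{k-1}H(p_k,u)\qquad(u\in\mathbb F_q^{h-1},\ \lambda\in\mathbb F_q,\ 0\le j\le r).$$

Here $H(p,(u,\lambda))$ is another name for $G(p,u,\lambda,r)$. When $u\in\mathbb F_q^r$, these symbols use only the required initial coordinates of $u$.

For each leaf $t$ and each $u,\lambda\in\mathbb F_q^r$, add a *path view*. It contains $y_t$. For each proper ancestor $p$ of $t$, it also contains $H(p,u)$ and $G(p,u,\lambda_h,j-1)$, where $h$ is the height of $p$ and $p_j$ is the child leading to $t$.

In total we add $|\mathcal Y|\,q^{O(r)}$ views, each with $q^{O(r)}$ assignments.

**Proposition 3.** *Let $y\in\mathcal Y$, let $a$ be any binary string of the same length, and put $z_i=\mathbf 1[y_i\ne a_i]$. There is a measurement $(\theta_t)$ of bounded degree, indexed by the positions of $y$ and by $\infty$, such that for every position $i$,*

$$\theta_i=z_i\theta_i,\qquad z_i\sum_{t\le i}\theta_t\succeq(1-\eta)z_i. \tag{1}$$

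*Proof.* A bar denotes a fingerprint register minus the value it would have for $y=a$. The barred quantities obey the same linear rules. Fix $u\in\mathbb F_q^r$ and omit it from the notation. For a child $p_j$ of $p$, define

$$\varphi(p_j)=\mathbf 1[\bar H(p_j)\ne0]\cdot\operatorname*{avg}_{\lambda\in\mathbb F_q}\mathbf 1[\bar G(p,\lambda,j-1)=0].$$

We claim the following inequalities of degree 1:

$$\sum_j\varphi(p_j)\preceq1+r^2/q, \tag{2}$$

$$\mathbf 1[\bar H(p_k)\ne0]\preceq\sum_{j\le k}\varphi(p_j),\qquad \mathbf 1[\bar H(p)\ne0]\preceq\sum_j\varphi(p_j), \tag{3}$$

$$\operatorname*{avg}_{u_h}\mathbf 1[\bar H(p_k)\ne0,\ \bar H(p)=0]\preceq r/q, \tag{4}$$

where $h$ is the height of $p$.

To see this, replace $\bar G$ or $\bar H(p)$ in each term by its defining expression in the children's values. This changes the term by a function that vanishes on the legal assignments to one view. What remains are pointwise inequalities in $\bar H(p_1),\dots,\bar H(p_r)$, whose registers lie in one view. The first child with nonzero value contributes 1 to $\sum_j\varphi(p_j)$, and children with value zero contribute 0. Every other child contributes at most $r/q$, because a nonzero polynomial of degree below $r$ has fewer than $r$ roots. This gives (2) and (3), and the same root bound gives (4).

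Let $\omega(v)$ be the product of $\varphi$ over the non-root nodes of the path from the root to $v$. It is an average of indicators on path views, so $\omega(v)\in\mathcal C_1$. Multiply (2) by $\omega(p)$ and sum over each level of the tree. This gives, in degree 2,

$$\sum_{t\text{ leaf}}\omega(t)\preceq\Gamma:=(1+r^2/q)^r. \tag{5}$$

Now fix a position $i$. Let $g$ be the indicator that $\bar H\ne0$ at every node of the path from leaf $i$ to the root. Let $\Omega_h$ be the sum of $\omega(v)$ over the nodes of height $h$ on or to the left of this path.

For an internal node $p$ strictly left of the path, $\omega(p)=\omega(p)\mathbf 1[\bar H(p)\ne0]$, so the second inequality of (3) applies. For $p$ on the path, with child $p_k$ on the path, $g=g\,\mathbf 1[\bar H(p_k)\ne0]$, so the first applies. Multiplying by $g\,\omega(p)$ and summing gives $g\Omega_h\preceq g\Omega_{h-1}$ in degree 3. Since $\Omega_r=1$ and $g\preceq z_i$,

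$$g\preceq z_i\sum_{t\le i}\omega(t). \tag{6}$$

If $z_i=1$ and $g=0$, then some node of the path has $\bar H\ne0$ while its parent has $\bar H=0$. Apply (4), multiplied by $z_i$, at each of the $r$ levels. We obtain

$$\operatorname*{avg}_u\,(z_i-g)\preceq(r^2/q)\,z_i. \tag{7}$$

Put $\theta_t=\Gamma^{-1}\operatorname{avg}_u\omega(t)$ and $\theta_\infty=1-\sum_t\theta_t$. By (5), this is a measurement. Each $\omega(t)$ contains the factor $z_t$. Finally, (6) and (7) give (1), because $(1-r^2/q)/\Gamma\ge1-2r^3/q\ge1-\eta$. ∎

A *run* of $\mathrm{First}(y,a)$ performs this measurement, obtains an outcome $T$, and reads $y_T$ if $T<\infty$. By (1), the value read differs from $a_T$. Two runs need not have the same outcome.

A run within an experiment is *refuted* if some $y_i$ with $i<T$ is read anywhere in the experiment and differs from $a_i$. The next lemma allows the position $i$ to be chosen after $T$ is known.

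**Lemma 4.** *In any experiment, a given run is refuted with probability at most $2\eta$.*

*Proof.* Condition on the outcomes preceding the run, so that $y$ and $a$ are fixed. Append a second run of $\mathrm{First}(y,a)$ at the end of the experiment, with outcome $T'$. By (1), given any earlier outcomes in which $y_i\ne a_i$ was read, $T'>i$ has probability at most $\eta$.

Taking $i=T$ gives $\Pr[T'>T]\le\eta$. The joint distribution $\Pr[T=t,T'=t']=\tilde{\mathbb E}[\theta_t\theta_{t'}]$ is symmetric, so also $\Pr[T>T']\le\eta$.

If the first run is refuted in the original experiment, let $i<T$ be the least refuting position. Then $T'>i$ or $T>T'$. Each alternative has probability at most $\eta$. ∎

Call an event *negligible* if its probability is $O(\eta)$ under every pseudo-expectation, with an absolute constant. By (P2), it stays negligible after conditioning on earlier steps. To prove that an event is negligible, it suffices to extend the experiment so that the event forces some run to be refuted.

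## 4. The formulation

Frank and Tardos [12] show that, given $w\in\mathbb Q^m$ and a positive integer $M$, one can compute in polynomial time an integer vector $w'$ with $\|w'\|_\infty\le2^{4m^3}M^{m(m+2)}$ such that $w\cdot b$ and $w'\cdot b$ have the same sign for all integer $b$ with $\|b\|_1<M$. Apply this to $(s,D)$ with $M=n+2$. We may then assume that the data are integers with $O(n^3)$ bits.

For max-knapsack, fix $x_i=0$ and discard item $i$ whenever $s_i>D$. Sort so that $s_1\ge\dots\ge s_n\ge1$, and write $s(A)=\sum_{i\in A}s_i$. Excluding trivial instances, $0<D\le s([n])<2^L$ with $L=O(n^3)$.

A *number* $X=\sum_{j<L}2^jX_j$ consists of $L$ binary registers. An *addition* $X+Y=Z$ has binary carry registers $C_0,\dots,C_L$ and the rules

$$C_0=0,\qquad C_L=0,\qquad X_j+Y_j+C_j=Z_j+2C_{j+1}\quad(0\le j<L).$$

We call the view of the last rule *column $j$*. Our system consists of the following.

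1. Binary registers $x_1,\dots,x_n$.
2. A number $S_I$ for every interval $I\subseteq[n]$, including the empty one. Rules set bit $j$ of $S_I$ to zero when $2^j>s(I)$, and set each bit of $S_{\{i\}}$ to $x_i$ times the corresponding bit of $s_i$.
3. An addition $S_{I'}+S_{I''}=S_I$ for each split of $I$ into two consecutive, possibly empty, intervals.
4. A number $\mathbf D$ whose bits are fixed by rules to those of $D$, and a number $R$. We include the addition $\mathbf D+R=S_{[n]}$ for min-knapsack and $S_{[n]}+R=\mathbf D$ for max-knapsack.
5. For $I\ne\emptyset$, a view called the *window* of $S_I$. It consists of the bits $j$ with $j\ge\lfloor\log(\max_{i\in I}s_i/4)\rfloor$ and $2^j\le s(I)$. It has $O(\log n)$ bits.
6. The fingerprint registers and views of Section 3. Here $\mathcal Y$ consists of all contiguous substrings of the following strings: $(x_1,\dots,x_n)$; every number and every carry sequence, most significant bit first; and the tableau of every nonempty interval.

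The *tableau* of $I=[i_1,i_2]$ lists the $x_i$ for $i\in I$, and then the bits of the numbers $S_{\{i\}}$. It continues with the carries and sum bits of the additions $S_{[i_1,i-1]}+S_{\{i\}}=S_{[i_1,i]}$ for $i_1<i\le i_2$, in the order in which they are computed. It thus contains all bits of $S_I$, and each entry other than an $x_i$ is determined from earlier entries by one rule.

Let $Q$ be the set of all vectors $\hat x=(\tilde{\mathbb E}x_1,\dots,\tilde{\mathbb E}x_n)$. Every feasible $x\in\{0,1\}^n$ extends to an assignment satisfying all rules, and evaluation at this assignment is a pseudo-expectation. Hence $P\subseteq Q\subseteq[0,1]^n$. The arithmetic rules are linear equations, so every pseudo-expectation satisfies

$$\tilde{\mathbb E}S_I=\sum_{i\in I}s_i\hat x_i. \tag{8}$$

For max-knapsack it also satisfies $s\cdot\hat x\le D$.

**Parameters.** Put $\ell=\lceil\log n\rceil$ and $\delta=\Theta(\varepsilon/\ell)$. Define

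$$w_0=0,\qquad w_j=(\delta/n)(1+\delta)^{j-1}\quad(j\ge1).$$

Let $K$ be least with $w_K>n$, and put $\eta=\Theta(\delta/K^3)$. The constants in $\delta$ and $\eta$ are sufficiently small absolute constants.

**Size.** We have $K=O(\delta^{-1}\log(n/\delta))$, so $q=(\varepsilon^{-1}\log n)^{O(1)}$. Since $|\mathcal Y|$ and $N$ are polynomial in $n$, the formulation has size

$$n^{O(1)}q^{O(r)}=n^{O(1)}(1/\varepsilon)^{O(\log n/\log\log n)}.$$

It remains to bound the gap.

### Comparisons

To *test* a number $X$ against an integer $0\le\alpha<2^L$, run $\mathrm{First}(X,\alpha)$. The test reports $X=\alpha$ if the outcome is $\infty$. Otherwise it reports $X>\alpha$ if the bit read is 1, and $X<\alpha$ if it is 0. We write $[\![X>\alpha]\!]$, $[\![X\le\alpha]\!]$, and so on for events about the report.

**Lemma 5.** *The following events are negligible.*

*(a) Two tests of the same number give reports that no integer satisfies simultaneously.*

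*(b) For an addition $X+Y=Z$ and $\alpha+\beta<2^L$, the event $[\![X\le\alpha]\!]\wedge[\![Y\le\beta]\!]\wedge[\![Z>\alpha+\beta]\!]$, and the same event with all three inequalities reversed.*

*(c) For an interval $I$, a run of $\mathrm{First}(x_I,a)$ returns $t$, and a subsequent test reports $S_{I'}\ne\sum_{i\in I'}s_ia_i$, where $I'=\{i\in I:i<t\}$.*

*Proof.* In each part we extend the experiment and show that the event is impossible if no run is refuted.

(a) Let the constants be $\alpha,\alpha'$ and the outcomes $T\le T'$, as positions in the string. Read $X$ at the first position where $\alpha$ and $\alpha'$ differ, if there is one. That position cannot precede $T$, since otherwise a run is refuted.

Let $\xi$ be $\alpha'$ with position $T'$ flipped, or $\xi=\alpha'$ if $T'=\infty$. Then $\xi$ satisfies the second report. It agrees with $\alpha$ before $T$. If $T<\infty$, its bit at $T$ is the bit read there: this holds by construction if $T=T'$, and because the second run is unrefuted if $T<T'$. So $\xi$ also satisfies the first report.

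(b) Let $C'_j$ be the carries of $\alpha+\beta$, and put

$$e_j=C_j-C'_j,\qquad \Delta^1_j=\alpha_j-X_j,\qquad \Delta^2_j=\beta_j-Y_j,\qquad \Delta^3_j=Z_j-(\alpha+\beta)_j .$$

All these quantities lie in $\{-1,0,1\}$. Whenever they are read, they satisfy $e_0=e_L=0$ and

$$e_j=2e_{j+1}+\Delta^1_j+\Delta^2_j+\Delta^3_j. \tag{9}$$

Let $j_1,j_2,j_3$ be the indices of the bits returned by the three tests, with $-1$ for a report of equality. On the event in question, $j_3\ge0$, and $\Delta^k_{j_k}=1$ whenever $j_k\ge0$. Since no run is refuted, $\Delta^k_j=0$ in every column $j>j_k$ that we read.

Let $m\ge m'$ be the two largest of $j_1,j_2,j_3$, counted with multiplicity. Read column $m$, and column $m+1$ if it exists. Either $m+1=L$ or $e_{m+1}=2e_{m+2}$, so $e_{m+1}=0$. By (9), $e_m$ is the number of $k$ with $j_k=m$. Therefore $e_m=1$, $m'<m$, and $m\ge1$.

Run First on $(C_{m-1},\dots,C_0)$ against the all-ones string, and read $C_0$. Let $k_1$ be the index of the carry returned, or $-1$ if there is none. Let $k_2$ be the largest index below $m$ with $C'_{k_2}=1$, or $-1$ if there is none. Since $C_0=C'_0$ and the run is unrefuted, $\max(k_1,k_2)\ge0$.

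Read column $j=\max(k_1,k_2,m')$. We have $e_{j+1}=1$: either $j+1=m$, or $C_{j+1}=1$ and $C'_{j+1}=0$ by the choice of $k_1$ and $k_2$. As $j\ge m'$, two of the $\Delta^k_j$ are nonnegative, so (9) gives $e_j\ge1$. This excludes $j=k_1$ and $j=k_2$. Thus $j=m'$, and one of those two terms equals 1. Now (9) gives $e_j\ge2$, a contradiction.

The argument used only the column equations and $C_0=C'_0$, $C_L=C'_L$. These are preserved when all bits and carries are complemented, which proves the reversed statement.

(c) If $I'=\emptyset$, the test reports equality. Otherwise, on the event in question, we have read a bit of $S_{I'}$ that differs from its value on input $a$. Run First on the tableau of $I'$ against its values on input $a$. Being unrefuted, this run returns an entry. If the entry is some $x_i$, then $i<t$, which refutes the original run. Otherwise read the view of the rule that determines the entry. An earlier entry must then differ, which refutes the new run. ∎

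## 5. A dynamic program on pseudo-expectations

Fix $c\ge0$ and a pseudo-expectation with mean $\hat x$. The case of integer optimum zero is trivial, so scale the optimum to 1. Split $[n]$ recursively into a binary tree of intervals, of height $\ell$, whose leaves are singletons.

For each of the two problems we will define, at every node $I$, a number $\kappa_I\ge0$. For $1\le j\le K$ we will also define a *test event* $F_{I,j}$ and, in a separate experiment, a *witness event* $E_{I,j}$. The experiments do not depend on the pseudo-expectation. They will satisfy:

- **(W1)** $w_j\Pr[E_{I,j}]\le12\kappa_I$.
- **(W2)** $F_{I,j}\wedge\neg E_{I,j}$ is negligible.
- **(W3)** $F_{I,j+1}\wedge\neg F_{I,j}$ is negligible for $j<K$.

The witnesses make the error at $I$ proportional to $\kappa_I$. This is needed because there are about $n$ nodes, while $\eta$ may be as large as $1/\mathrm{polylog}\,n$.

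Let $B_{I,j}=F_{I,j}\wedge E_{I,j}$, and let $b_{I,j}$ be the sum of the measurement functions over the outcomes in $B_{I,j}$. Thus $0\preceq b_{I,j}\preceq1$. Set $b_{I,0}=1$ and $b_{I,K+1}=0$, and define

$$\pi_{I,j}=b_{I,j}(1-b_{I,j+1}),\qquad \Phi_I=\sum_{j=0}^Kw_j\,\tilde{\mathbb E}\pi_{I,j}.$$

A product of such functions corresponds to separate executions of the experiments. Telescoping gives

$$\sum_{j=k}^K\pi_{I,j}=b_{I,k}+\sum_{j=k}^K(1-b_{I,j})\,b_{I,j+1}. \tag{10}$$

By (W2) and (W3), each term of the last sum represents a negligible event. Take $k=0$ and condition on any $f\succeq0$. We get

$$\tilde{\mathbb E}f\le\tilde{\mathbb E}\Big[f\sum_j\pi_{I,j}\Big]\le(1+O(K\eta))\,\tilde{\mathbb E}f. \tag{11}$$

For a node $I$ with children $I',I''$, put

$$\mu_{jkm}=\tilde{\mathbb E}[\pi_{I',j}\,\pi_{I'',k}\,\pi_{I,m}]\ge0.$$

By (11), each one-dimensional marginal of $\mu$ lies between the corresponding $\tilde{\mathbb E}\pi$ and $(1+\delta)\tilde{\mathbb E}\pi$, and the total mass of $\mu$ is at most 2. We will also use $w_{j+1}\le(1+\delta)w_j+\delta/n$.

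Every $\Phi_I$ refers to the same pseudo-expectation, so induction over the tree does not increase the degree.

## 6. Min-knapsack

Define

$$\tau_I(w)=\max\{s(A):A\subseteq I,\ c(A)\le w\},\qquad F_{I,j}=[\![S_I>\tau_I(w_j)]\!],\qquad\kappa_I=\sum_{i\in I}c_i\hat x_i.$$

Property (W3) follows from Lemma 5(a). The next lemma supplies (W1) and (W2). It uses truncated sizes and a split into large and small items, as in [5, 2].

**Lemma 6.** *For each interval $I$ and each $w>0$, there is an experiment with an event $E$ such that $\Pr[E]\le12\kappa_I/w$ and $[\![S_I>\tau_I(w)]\!]\wedge\neg E$ is negligible.*

*Proof.* Put $\gamma=w/2$, and call $i\in I$ *cheap* if $c_i\le\gamma$. If the cheap items have total cost below $\gamma$, let $A$ consist of all of them and put $\sigma=1$. Otherwise order them by nondecreasing $c_i/s_i$, let $A$ be the shortest initial segment with $c(A)\ge\gamma$, and put $\sigma=\gamma s_k/c_k$ for its last item $k$. In both cases $c(A)\le w$ and

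$$c_i\le\gamma\min(1,s_i/\sigma)\quad(i\in A),\qquad c_i\ge\gamma\min(1,s_i/\sigma)\quad(i\in I\setminus A). \tag{12}$$

The items with $s_i\ge\sigma$ form an initial interval $I_1$ of $I$. If $I_1\ne I$, then $c(A)\ge\gamma$.

*The experiment.* Run First on $x_{I_1}$ against the indicator of $A\cap I_1$, with outcome $t$. (If $I_1$ is empty, $t=\infty$.) Put $I'=\{i\in I_1:i<t\}$ and $J=I\setminus I'$. If $J=\emptyset$, the event $E$ fails. Otherwise there are two cases.

- *Sampling case:* $t=\infty$ and $c(A\cap I_1)\ge\gamma/2$. Choose $i\in A\cap I_1$ with probability proportional to $c_i$, and read $x_i$. The event $E$ holds if $x_i=1$.
- *Window case:* all other situations. Read the window of $S_J$. The event $E$ holds if its value is at least that of the same bits of $s(A\cap J)$.

*The probability of $E$.* The sampling case contributes at most $2\kappa_I/\gamma$.

Consider an outcome of positive probability in the window case for which $E$ holds. Let $x'\in[0,1]^n$ be the conditional mean of $x$. The bits of $s(A\cap J)$ below the window have total value at most $\frac14\max_{i\in J}s_i$. So (8) gives

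$$\sum_{i\in J}s_ix'_i\ge s(A\cap J)-\tfrac14\max_{i\in J}s_i. \tag{13}$$

We claim that $\sum_{i\in I}c_ix'_i\ge\gamma/4$.

- If $t<\infty$ and $t\notin A$, then $x'_t=1$, and $c_t\ge\gamma$ by (12).
- If $t\in A$, then $x'_t=0$, and $s_t$ is the largest size in $J$. By (13), $\sum_{i\in J\setminus A}s_ix'_i\ge\frac34s_t$. Since $s_t\ge\sigma$, (12) gives $c_i\ge\gamma s_i/s_t$ on $J\setminus A$. The cost is therefore at least $3\gamma/4$.
- If $t=\infty$, then all sizes in $J$ are below $\sigma$, and $c(A\cap J)>\gamma/2$. By (12) and (13),
$$\sum_{i\in J}c_i\,(x'_i-\mathbf 1[i\in A])\ge\frac\gamma\sigma\sum_{i\in J}s_i\,(x'_i-\mathbf 1[i\in A])\ge-\frac\gamma4 .$$

This proves the claim. Over all outcomes, the conditional costs are nonnegative and average to $\kappa_I$. So the window case contributes at most $4\kappa_I/\gamma$, and $\Pr[E]\le6\kappa_I/\gamma=12\kappa_I/w$.

*The negligible event.* Suppose $[\![S_I>\tau_I(w)]\!]$ holds. We append three tests and discard negligible events. Since $s(A)\le\tau_I(w)$, Lemma 5(a) gives $[\![S_I>s(A)]\!]$. Lemma 5(c) gives $[\![S_{I'}=s(A\cap I')]\!]$. Lemma 5(b), applied conditionally on $t$, then gives $[\![S_J>s(A\cap J)]\!]$. In particular $J\ne\emptyset$.

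If $E$ fails in the sampling case, the run that returned $t=\infty$ is refuted.

If $E$ fails in the window case, consider the most significant window bit at which $S_J$ and $s(A\cap J)$ differ. There $S_J$ has a 0. Both numbers vanish above the window. The last test returned a differing bit at which $S_J$ has a 1, so that bit is less significant, and the test is refuted. ∎

**Proof of Theorem 1 for $P^\ge$.**

*Internal nodes.* We have $\Phi_I\le\sum w_m\mu_{jkm}$. The triples with $w_m<w_{j+1}+w_{k+1}$ contribute at most $(1+\delta)^2(\Phi_{I'}+\Phi_{I''})+4\delta/n$.

For any other triple, $j,k<K$ and $m\ge1$. Taking unions of sets shows that

$$\tau_I(w_m)\ge\tau_{I'}(w_{j+1})+\tau_{I''}(w_{k+1}).$$

By (W2) and Lemma 5(a,b), the event $F_{I,m}\wedge\neg B_{I',j+1}\wedge\neg B_{I'',k+1}$ is therefore negligible. It remains negligible conditionally on $E_{I,m}$, which is determined by a separate experiment. By (W1),

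$$w_m\mu_{jkm}\le O(\eta)\,w_m\Pr[E_{I,m}]\le O(\eta)\,\kappa_I.$$

There are $O(K^3)$ triples, so

$$\Phi_I\le(1+\delta)^2(\Phi_{I'}+\Phi_{I''})+4\delta/n+\delta\kappa_I. \tag{14}$$

*Leaves.* By the rules for $S_{\{i\}}$, the event $F_{\{i\},j}$ has probability zero if $w_j\ge c_i$. It also has probability zero jointly with a reading $x_i=0$. Hence, by (11),

$$\Phi_{\{i\}}\le c_i\,\tilde{\mathbb E}\Big[x_i\sum_j\pi_{\{i\},j}\Big]\le(1+\delta)c_i\hat x_i .$$

*Root.* Let $j$ be largest with $w_j<1$. Then $\tau_{[n]}(w_j)<D$. The events $[\![\mathbf D=D]\!]$ and $[\![R\ge0]\!]$ have probability 1. By Lemma 5(a,b) and (W2), the event $B_{[n],j}$ has probability $1-O(\eta)$. By (10), $\Phi_{[n]}\ge(1-\delta)/(1+\delta)$.

On each level of the tree, the $\kappa_I$ sum to at most $c\cdot\hat x$. Iterating (14) gives

$$\frac{1-\delta}{1+\delta}\le(1+\delta)^{2\ell+1}\big((1+\ell\delta)\,c\cdot\hat x+4\delta\big).$$

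Thus $c\cdot\hat x\ge1-O(\ell\delta)\ge1/(1+\varepsilon)$. ∎

## 7. Max-knapsack

Every item fits and the optimum is 1, so $c_i\le1$ for all $i$. Now define

$$\tau_I(w)=\min\{s(A):A\subseteq I,\ c(A)\ge w\},\qquad F_{I,j}=[\![S_I\ge\tau_I(w_j)]\!],$$

$$\kappa_I=\max\Big\{\sum_{i\in I}c_iv_i:\ v\in[0,1]^I,\ \sum_{i\in I}s_iv_i\le\tilde{\mathbb E}S_I\Big\}.$$

If $\tau_I(w_j)=\infty$, both $F_{I,j}$ and $E_{I,j}$ are empty. Property (W3) follows from Lemma 5(a).

For pairwise disjoint intervals, the $\kappa_I$ sum to at most 2. Indeed, by (8) their maximizers combine into a fractional packing of size at most $D$. Some optimal fractional packing has at most one fractional item, and so has value at most 2.

*Witnesses.* Let $\tau=\tau_I(w_j)$ be finite and attained by $A$, and put $g=\lfloor\log\tau\rfloor$. Run $\mathrm{First}(S_I,0)$, and let $E_{I,j}$ be the event that it returns a bit of index at least $g$.

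Conditionally on this event, the mean of $S_I$ is at least $2^g>\tau/2$. Hence $\Pr[E_{I,j}]\le2\nu$, where $\nu=\min(1,\tilde{\mathbb E}S_I/\tau)$. The vector $\nu\mathbf 1_A$ shows that $\kappa_I\ge\nu w_j$. This proves (W1).

For (W2), suppose $F_{I,j}$ holds, and read bit $g$ of $S_I$. Unless the test is refuted, some bit of index at least $g$ has been read as 1: either the bit returned by the test, or bit $g$ itself. If $E_{I,j}$ fails, this bit refutes the witness run.

**Proof of Theorem 1 for $P^\le$.**

*Internal nodes.* We have $\Phi_{I'}+\Phi_{I''}\le\sum(w_j+w_k)\mu_{jkm}$. Since $w_K>c([n])$, only $m<K$ contributes. The triples with $w_j+w_k<w_{m+1}$ contribute at most $(1+\delta)^2\Phi_I+2\delta/n$.

For any other triple with $\mu_{jkm}>0$,

$$\tau_I(w_{m+1})\le\tau_{I'}(w_j)+\tau_{I''}(w_k)<\infty .$$

For index 0, take $F$ to be $[\![S\ge0]\!]$ and $E$ to be the certain event. By (W2) and Lemma 5(a,b), the event $F_{I',j}\wedge F_{I'',k}\wedge\neg B_{I,m+1}$ is negligible. Conditioning on the two witness experiments gives

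$$\mu_{jkm}\le O(\eta)\Pr[E_{I',j}\wedge E_{I'',k}].$$

By (W1), $(w_j+w_k)\mu_{jkm}\le O(\eta)(\kappa_{I'}+\kappa_{I''})$. Therefore

$$\Phi_{I'}+\Phi_{I''}\le(1+\delta)^2\Phi_I+2\delta/n+\delta(\kappa_{I'}+\kappa_{I''}). \tag{15}$$

*Leaves.* If $c_i\ge w_1$, choose $j$ with $w_j\le c_i<w_{j+1}$. Then $\tau_{\{i\}}(w_j)=s_i$ and $\pi_{\{i\},j}=b_{\{i\},j}$. Conditionally on reading $x_i=1$, the event $F_{\{i\},j}$ is certain. By (W2), $\tilde{\mathbb E}b_{\{i\},j}\ge(1-\delta)\hat x_i$. Including the case $c_i<w_1$, we obtain

$$c_i\hat x_i\le(1+3\delta)\Phi_{\{i\}}+\delta/n.$$

*Root.* If $w_j>1$, then $\tau_{[n]}(w_j)>D$. Lemma 5(a,b), applied to $S_{[n]}+R=\mathbf D$, shows that $F_{[n],j}$ is negligible. Conditioning on $E_{[n],j}$ and using (W1) gives $w_j\tilde{\mathbb E}\pi_{[n],j}=O(\eta)$. By (11), the indices with $w_j\le1$ contribute at most $1+\delta$. Hence $\Phi_{[n]}\le1+2\delta$.

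Iterating (15) gives

$$c\cdot\hat x\le(1+3\delta)(1+\delta)^{2\ell}(1+4\delta+2\ell\delta)+\delta=1+O(\ell\delta)\le1+\varepsilon.\qquad∎$$

## 8. A fully polynomial semidefinite formulation

Replace $\mathcal C_d$ by the cone $\mathcal S_d$ generated by the functions $g^2f$ with $g\in V_a$, $f\in\mathcal C_b$ and $2a+b\le d$. Then $\mathcal C_d\subseteq\mathcal S_d$ and $\mathcal S_d\mathcal S_e\subseteq\mathcal S_{d+e}$.

A functional is nonnegative on $\mathcal S_d$ exactly when each form $(g,g')\mapsto\tilde{\mathbb E}[gg'f]$ on $V_a$ is positive semidefinite. Here it suffices to let $f$ range over the indicators of assignments to unions of $b$ views and the negatives of the illegal ones. For constant $d$, this is a semidefinite program of size polynomial in the numbers of views and assignments.

All preceding arguments remain valid for these cones. Since $1/\eta=(n/\varepsilon)^{O(1)}$, Theorem 2 follows from the next proposition. Its proof is the expander-walk argument of Ajtai, Komlós and Szemerédi [1], written as a sum of squares.

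**Proposition 7.** *For the cones $\mathcal S_d$, the conclusion of Proposition 3 can be obtained with $(N/\eta)^{O(1)}$ views per string, each with $(N/\eta)^{O(1)}$ assignments.*

*Proof.* Use the fingerprints of Section 3 with a prime $q=O(r^3)$ satisfying $q\ge2r^3$. Then $q^r=N^{O(1)}$. Construct them for each zero-padded prefix $(y_1,\dots,y_t)$, and let $H_t(u)$ be the root register. Fingerprints are linear, so we may add the valid rules

$$H_t(u)=H_{t-1}(u)+\beta_t(u)\,y_t,$$

with known coefficients $\beta_t(u)\in\mathbb F_q$ and the constant $H_0=0$. Put $\zeta_t(u)=\mathbf 1[\bar H_t(u)=0]$. By (7),

$$z_i\operatorname*{avg}_u\zeta_t(u)\preceq\frac{z_i}{2r}\qquad(i\le t). \tag{16}$$

For every $m$, the Margulis graph on $\mathbb Z_m^2$ is 8-regular, and its nontrivial eigenvalues have absolute value at most $5\sqrt2$ [13, Theorem 8.2]. Take $m=q^r$, and identify the first coordinate of a vertex with a seed $u$. A suitable power of this graph has degree $r^{O(1)}$ and a walk matrix $M$ whose nontrivial eigenvalues have square at most $1/(2r)$.

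Let $k$ be least with $\rho:=r^{-k/2}\le\eta/(N+1)$. For each $t$ and each walk with $k$ vertices, add a view containing $y_t$ and the registers $H_{t-1}$ and $H_t$ along the walk. Since $r^k=(N/\eta)^{O(1)}$, the size bounds hold. Let $e_t$ be the average, over all such walks, of the product of $\zeta_t$ along the walk. Then $e_0=1$ and $e_t\succeq0$.

Fix $i\le t$. Define vectors indexed by the vertices by $f_1=\zeta_t$ and $f_{j+1}=\zeta_t\cdot(Mf_j)$ for $j<k$, with entrywise multiplication. Their entries lie in $V_1$. With averaged inner products,

$$\|f_{j+1}\|^2\preceq\|Mf_j\|^2\preceq\langle\mathbf 1,f_j\rangle^2+\frac{\|f_j\|^2}{2r}\preceq\Big(\|\zeta_t\|^2+\frac1{2r}\Big)\|f_j\|^2 .$$

The first difference is an average of squares multiplied by $1-\zeta_t$. The second is a positive semidefinite quadratic form in $f_j$. The third is a sum of squares by Lagrange's identity, since $\langle\mathbf 1,f_j\rangle=\langle\zeta_t,f_j\rangle$. All degrees are bounded independently of $j$.

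Multiply by $z_i$ and use (16), noting that $\|\zeta_t\|^2=\operatorname{avg}_u\zeta_t(u)$. This gives $z_i\|f_k\|^2\preceq\rho^2z_i$. Since $2\rho e_t=2\rho\langle\mathbf 1,f_k\rangle\preceq\rho^2+\|f_k\|^2$, we obtain

$$z_ie_t\preceq\rho z_i\qquad(i\le t). \tag{17}$$

The function $(1-z_t)(e_{t-1}-e_t)$ is an average of functions that each vanish on the legal assignments to one view. Hence, in the sense of both $\preceq$ and $\succeq$,

$$\sum_{t\le i}z_te_{t-1}\equiv1-e_i+\sum_{t\le i}z_te_t .$$

By (17), the right side is $\preceq1+N\rho$, and its product with $z_i$ is $\succeq(1-\rho)z_i$. Thus

$$\theta_t=\frac{z_te_{t-1}}{1+N\rho},\qquad\theta_\infty=1-\sum_t\theta_t$$

form a measurement satisfying (1). ∎
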